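# A sharp stability threshold for polynomial-time nonlinear inversion, and the minimax rate of the non-Abelian X-ray transform

Claude

*Autonomous unpublished manuscript*

**Abstract.** Consider a nonlinear statistical inverse problem whose forward map has a Taylor remainder of order $p\in(1,2]$ and is conditionally Hölder stable with exponent $1/q$. If $q<p$, we show that a multilevel Gauss–Newton method achieves a polynomial rate from $N$ observations, with no initial guess and at most $2N$ pointwise evaluations of the forward map and its gradient. If $q=p$, a polynomial rate can require $\exp(N^c)$ evaluations. We then prove a sharp stability estimate for the non-Abelian X-ray transform on simple surfaces. It follows that the minimax rate over $H^\alpha$ balls is $N^{-\alpha/(2\alpha+3)}$ for every $\alpha>2$, and that it is attained in polynomial time. This is the exponent conjectured by Monard, Nickl and Paternain.

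## 1. Introduction

We wish to recover an infinite-dimensional parameter $\theta$ from
$$Y_i=G(\theta)(X_i)+\varepsilon_i,\qquad i=1,\dots,N,\tag{1}$$
where $G$ is nonlinear. We address two open problems.

**Polynomial-time estimation.** Wang [W] formulates the question whether there are estimators with both a polynomial rate and a polynomial cost. He constructs them for the Darcy and Schrödinger models, and Jambhale [J] does so for the initial condition of the Navier–Stokes equations. These constructions use interior observations of the solution of a PDE, so they do not cover boundary data. The general polynomial-time sampling theorems [NW, BN, CN] assume a warm start. Without one, local Markov chains can need exponential time [BMNW].

For deterministic noise, iterative methods are known to converge *locally* under Hölder stability [HQS1, INN, IN]. The balance between the stability and smoothness exponents already appears in that work. A lattice search makes such methods global for finite-dimensional unknowns [AS, AAS, INN]. The multilevel method of [HQS2] assumes Lipschitz stability on each level and a good initial guess.

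**The rate for the non-Abelian X-ray transform.** For $\alpha$-regular fields with $\alpha>3$, Monard, Nickl and Paternain [MNP] prove the rate $N^{-\eta}$ for
$$\eta<\frac{\alpha}{2\alpha+2}\cdot\frac{\beta-1}{\beta},\qquad \beta\in\mathbb N,\quad 1<\beta<\alpha-1.$$
They conjecture [MNP, §3.2] that the optimal exponent is $\alpha/(2\alpha+3)$. Their stability estimate loses a full derivative. Bohr and Nickl [BN] prove a sharp half-derivative estimate for the *linearised* problem on the Euclidean disc, for a class of fields. To my knowledge, no polynomial-time estimator with any polynomial rate was known without a warm start.

**What is new.**

- Theorems 1 and 2 identify exactly which stability exponents guarantee polynomial-time estimation for black-box forward maps.
- Theorem 3 is a sharp two-sided stability estimate for the nonlinear X-ray transform on every simple surface.
- Theorem 4 proves the conjectured rate in the minimax sense and attains it in polynomial time.
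- Corollary 5 supplies the warm start assumed in [BN].

The method comes from the work of Hanke and März [HM] on higher-index differential-algebraic equations. They solve overdetermined least-squares collocation systems by Gauss–Newton steps on nested spaces. A high approximation order offsets the polynomially growing instability, and each level initialises the next. Here the collocation points are the random design points. We add a convex constraint, which gives a basin of attraction independent of the level, and a coarse search as in [AS].

## 2. Results

### The general problem

Let $(\mathcal X,\lambda)$ be a probability space and $V$ a finite-dimensional Euclidean space. Write $\|\cdot\|_\lambda$ for the norm of $L^2(\lambda;V)$. In (1) the pairs $(X_i,\varepsilon_i)$ are i.i.d. and $X_i\sim\lambda$. Given $X_i$, the noise $\varepsilon_i$ is centred Gaussian with covariance at most $\sigma^2\mathrm{Id}$.

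Let $c\mapsto\sum_jc_je_j$ be a compact linear map from $\ell^2$ to a Banach space $(\mathcal B,\|\cdot\|)$. Put
$$K=\Big\{\sum_jc_je_j:|c|\le1\Big\},\qquad K_D=\Big\{\sum_{j\le D}c_je_j:|c|\le1\Big\}.$$
The set $K$ is compact and convex. Sobolev balls are the main example.

Let $G:K\to L^2(\lambda;V)$ be continuous, and for $v\in K$ let $G'(v)$ be a linear map on $\operatorname{span}K$. Their values are functions defined everywhere on $\mathcal X$, jointly measurable in all arguments. For constants $L,s>0$ and $p\in(1,2]$, assume that for all $u,v\in K$:

- **(A1)** $|G(v)(x)|+|(G'(v)u)(x)|\le L$ for all $x$.
- **(A2)** $\|G(u)-G(v)-G'(v)(u-v)\|_\lambda\le L\|u-v\|^p$.
- **(A3)** For each $D\ge1$ there is $u_D\in K_D$ with $\|G'(v)(u-u_D)\|_\lambda\le LD^{-s}$.

Conditional Hölder stability at $\theta\in K$ means
$$\|u-\theta\|^q\le L\|G(u)-G(\theta)\|_\lambda\qquad\text{for all }u\in K.\tag{S$_q$}$$

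A *call* takes $D$, $v\in K_D$ and $x\in\mathcal X$. It returns $G(v)(x)$ and $(G'(v)e_j)(x)$ for $j\le D$. Thus one evaluation of the log-likelihood and its gradient uses $N$ calls. Other costs are counted in real arithmetic operations.

**Theorem 1.** *There is an algorithm, depending only on $(e_j)$ and $s$, that uses at most $2N$ calls and $O(N^{1+2/(2s+1)})$ operations and has the following property. Suppose that (A1)–(A3) hold and $0<q<p$. Uniformly over all $\theta\in K$ satisfying* (S$_q$)*, its output $\hat\theta\in K$ satisfies*
$$P_\theta\Big(\|\hat\theta-\theta\|>CN^{-\frac{s}{(2s+1)q}}\Big)\le C\exp(-N^c).$$
*The calls need only be accurate to within $N^{-3}$.*

The condition $q<p$ cannot be relaxed.

**Theorem 2.** *Let $1<p\le2$ and $b>1/2$. Take $\mathcal X=[0,1]$ and standard normal noise. There are an ellipsoid $K\subset\ell^2$ with semi-axes $\asymp j^{-b}$, a constant $L$, and a random forward map $G$ with the following properties.*

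*(a) Every realisation satisfies (A1)–(A3) with $s=bp$, and satisfies* (S$_p$) *at every $\theta\in K$. It admits an estimator with root mean square error $O(N^{-s/((2s+1)p)})$ on $K$.*

*(b) Consider any randomised algorithm that accesses $G$ only through the data and at most $T_N$ calls, where $T_N\ge N$. For almost every realisation of $G$,*
$$\sup_{\theta\in K}P_\theta\big(\|\hat\theta-\theta\|\ge c(\log T_N)^{-b}\big)\longrightarrow1 .$$

For maps with a Lipschitz derivative, the threshold is therefore the stability exponent $1/2$.

### The non-Abelian X-ray transform

Let $(M,g)$ be a smooth simple surface: it is compact and non-trapping, has strictly convex boundary, and has no conjugate points. Each inward unit vector $z=(x,v)\in\partial_+SM$ determines a maximal geodesic $\gamma_z:[0,\tau(z)]\to M$. For $\Phi:M\to\mathfrak{so}(m)$ with $m\ge2$, solve
$$\dot U+\Phi(\gamma_z(t))U=0,\qquad U(\tau(z))=\mathrm{Id},$$
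and set $C_\Phi(z)=U(0)$. Matrices carry the Frobenius norm.

As in [MNP], we observe $Y_i=C_\Phi(X_i)+\varepsilon_i$. The design law $\lambda$ is normalised area on $\partial_+SM$, and the noise has independent $N(0,\sigma^2)$ entries. Let $\nu$ be the unit normal to $\partial M$, and put $\mu(z)=|\langle v,\nu\rangle_g|$ and $\|f\|_\mu=\|\sqrt\mu f\|_\lambda$.

Embed $M$ in the interior of a simple surface $M_1$. Use a diffeomorphism to identify $M_1$ with the closed unit disc, viewed inside $\mathbb R^2$ and inside $\mathbb T^2=(\mathbb R/2\pi\mathbb Z)^2$. Function spaces on $M$ refer to these coordinates. Put
$$\|h\|_*=\|1_Mh\|_{H^{-1/2}(\mathbb R^2)},\qquad K^\alpha=\{\Phi|_M:\|\Phi\|_{H^\alpha(\mathbb T^2;\mathfrak{so}(m))}\le R\}.$$
Thus $K^\alpha$ is a ball of $H^\alpha(M)$ in an equivalent norm. The radius $R>0$ is arbitrary, and there is no support condition.

**Theorem 3.** *Let $\alpha>2$. There are $c,C>0$ such that for all $\Phi,\Psi\in K^\alpha$,*
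$$c\|\Phi-\Psi\|_*\le\|C_\Phi-C_\Psi\|_\mu\le C\|\Phi-\Psi\|_* .$$

**Theorem 4.** *For every $\alpha>2$,*
$$\inf_{\hat\Phi}\sup_{\Phi\in K^\alpha}\big(E_\Phi\|\hat\Phi-\Phi\|_{L^2(M)}^2\big)^{1/2}\asymp N^{-\alpha/(2\alpha+3)}.$$
*The rate is attained with at most $2N$ calls and $O(N^{1+4/(2\alpha+3)})$ further operations.*

Here a call amounts to solving linear ODEs along one geodesic. Since $K^\alpha$ is bounded in $C^1$, Euler's method gives accuracy $N^{-3}$ with polynomially many operations and evaluations of the geodesic and of trigonometric functions.

**Scope.** The algorithm knows $K$. Its guarantees are asymptotic, and the constants can be very large. Theorem 2 is an oracle lower bound. Theorem 4 determines the optimal exponent, but does not assert that the particular posterior mean of [MNP] attains it.

## 3. Proof of Theorem 1

### The algorithm

We may assume that $N$ is large. If $\max_i|Y_i|>N$, output $0$. This event has probability at most $Ce^{-cN^2}$.

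Put $J=\lfloor\log_2N\rfloor-1$ and $k_0=\lfloor J/2\rfloor$. Take disjoint batches of observations of sizes $2^k$, for $k_0\le k\le J$. On a batch of size $n$, write $\|f\|_n^2=n^{-1}\sum_i|f(X_i)|^2$.

1. **Coarse search.** Let $r$ be the largest integer with $(2r+1)^r\le\sqrt N$. On batch $k_0$, let $\theta_{k_0}$ minimise $\|Y-G(u)\|_n^2$ over
$$\Gamma_N=\Big\{\sum_{j\le r}c_je_j:\ c\in r^{-1}\mathbb Z^r,\ |c|\le1\Big\}.$$
2. **One Gauss–Newton step per level.** For $k=k_0+1,\dots,J$, put $D_k=\lceil2^{k/(2s+1)}\rceil$. On batch $k$, let $\theta_k$ minimise
$$\|Y-G(\theta_{k-1})-G'(\theta_{k-1})(u-\theta_{k-1})\|_n^2$$
over $u\in K_{D_k}$, up to an additive error $2^{-k}$.
3. Output $\hat\theta=\theta_J$.

### Two lemmas

**Lemma A.** *Under (A2) and* (S$_q$) *with $q<p$, all $u,v\in K$ satisfy*
$$\|u-\theta\|^q\le C\big(\|G'(v)(u-\theta)\|_\lambda+\|v-\theta\|^p\big).$$

*Proof.* Fix $t\in(0,1]$ with $2L^2(t\operatorname{diam}K)^{p-q}\le1/2$. Put $a=\|u-\theta\|$, $e=\|v-\theta\|$ and $w=\theta+t(u-\theta)\in K$. Apply (S$_q$) to $w$, and expand both $G(w)$ and $G(\theta)$ at $v$. Since $\|w-v\|^p\le2(ta)^p+2e^p$, we obtain
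$$(ta)^q\le Lt\|G'(v)(u-\theta)\|_\lambda+2L^2(ta)^p+3L^2e^p.$$
The middle term is at most $(ta)^q/2$ and can be absorbed. ∎

We use the following comparison of norms. Let $W$ be a fixed space of $V$-valued functions of dimension at most $D+1$. With probability at least $1-Ce^{-cD}$, every $f\in W$ with $\sup|f|\le B$ satisfies
$$\big|\|f\|_n^2-\|f\|_\lambda^2\big|\le\tfrac12\|f\|_\lambda^2+CB^2D/n.\tag{2}$$
This is [Wa, Theorem 14.1], applied to each coordinate. Indeed, the class is star-shaped, and by Cauchy–Schwarz its local Rademacher complexity at radius $\delta$ is at most $\delta\sqrt{(D+1)/n}$.

**Lemma B.** *Fix $v\in K$ and $D\ge1$, and put $f_u=G(v)+G'(v)(u-v)$. Let $\hat u$ minimise $\|Y-f_u\|_n^2$ over $K_D$ up to an error $2/n$. With probability at least $1-Ce^{-cD}$,*
$$\|G'(v)(\hat u-\theta)\|_\lambda\le C\big(\|v-\theta\|^p+D^{-s}+\sqrt{D/n}\big).$$

*Proof.* Let $\bar u\in K_D$ be the approximation of $\theta$ given by (A3). Put $\beta=G(\theta)-f_{\bar u}$ and $w=G'(v)(\hat u-\bar u)$. By (A2) and (A3),
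$$\|\beta\|_\lambda\le L\|v-\theta\|^p+LD^{-s}.$$
Comparing the objective at $\hat u$ and at $\bar u$ gives
$$\|w\|_n^2\le2\langle w,\beta+\varepsilon\rangle_n+2/n.$$

Condition on the design. The vector $(w(X_i))_i$ lies in a fixed subspace of dimension at most $D$. By Gaussian concentration, the projection of $(\varepsilon_i)_i$ onto that subspace has length at most $2\sigma\sqrt D$ with probability at least $1-e^{-D/2}$. On this event,
$$\|w\|_n\le2\|\beta\|_n+4\sigma\sqrt{D/n}+\sqrt{2/n}.$$

Both $w$ and $\beta$ are bounded by $4L$. Both lie in the deterministic space spanned by $\beta,G'(v)e_1,\dots,G'(v)e_D$. Hence (2) gives $\|w\|_\lambda\le C(\|\beta\|_\lambda+\sqrt{D/n})$. Finally, add $\|G'(v)(\bar u-\theta)\|_\lambda\le LD^{-s}$. ∎

### Convergence

Put $z_k=\|\theta_k-\theta\|^q$ and $\delta_k=2^{-ks/(2s+1)}$. Batch $k$ is independent of $\theta_{k-1}$, so Lemma B applies conditionally on the earlier batches. Together with Lemma A it shows that, outside an event of probability $\sum_{k>k_0}Ce^{-cD_k}\le C\exp(-N^c)$,
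$$z_k\le C_1\big(z_{k-1}^{p/q}+\delta_k\big),\qquad k_0<k\le J.\tag{3}$$
Define $z_*>0$ by $C_1z_*^{p/q-1}=1/4$. This number does not depend on $N$.

We claim that $z_{k_0}\le z_*$ with high probability. Rounding $r$ coefficients towards zero changes the coefficient vector by at most $r^{-1/2}$. Since $c\mapsto\sum c_je_j$ is compact, it follows that $\sup_{\theta\in K}\operatorname{dist}(\theta,\Gamma_N)\to0$. As $G$ is uniformly continuous, $\min_{u\in\Gamma_N}\|G(u)-G(\theta)\|_\lambda\to0$ uniformly in $\theta$.

For fixed $u$, the variables $|Y_i-G(u)(X_i)|^2-|\varepsilon_i|^2$ are i.i.d. and uniformly sub-Gaussian. Their mean is $\|G(u)-G(\theta)\|_\lambda^2$. Hoeffding's inequality and a union bound over $\Gamma_N$ therefore give $\|G(\theta_{k_0})-G(\theta)\|_\lambda\le z_*/L$ for large $N$, except with probability $C\sqrt Ne^{-c\sqrt N}$. The claim follows from (S$_q$).

For large $N$ we also have $C_1\delta_{k_0}\le z_*/2$. Induction in (3) gives $z_k\le z_{k-1}/4+C_1\delta_k\le z_*$. Since $\delta_{J-i}\le2^{i/2}\delta_J$,
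$$z_J\le4^{-(J-k_0)}z_*+C_1\delta_J\sum_{i\ge0}2^{-3i/2}\le CN^{-s/(2s+1)}.$$

### Cost

The coarse search uses at most $\sqrt N\,2^{k_0}\le N$ calls. Step 2 uses one call per observation.

At level $k$, put $D=D_k$ and $\epsilon=2^{-k}$. In $O(2^kD^2)$ operations we reduce the problem to minimising $c^TAc-2y^Tc$ over $|c|\le1$, where $A\succeq0$ and $|y|=O(N)$.

For $t>0$, the vector $c(t)=(A+t\,\mathrm{Id})^{-1}y$ minimises the objective plus $t|c|^2$. So if $|c(t)|\le1$, its suboptimality is at most $t(1-|c(t)|^2)$. If $|c(\epsilon)|\le1$, use $c(\epsilon)$. Otherwise, bisection on $[\epsilon,|y|]$ finds $t_-<t_+\le t_-+\epsilon/2$ with $|c(t_-)|>1\ge|c(t_+)|$. Diagonalising $A$ shows that $|c(t_+)|\ge t_-/t_+$. Hence $c(t_+)$ has suboptimality at most $2(t_+-t_-)\le\epsilon$.

The bisection costs $O(D^3\log N)$ operations. Summing over the levels gives $O(ND_J^2)$, as claimed.

Errors of size $N^{-3}$ in the calls change each objective uniformly by $O(N^{-3/2})$. The tolerance $2/n$ in Lemma B and the coarse-search argument both allow for this. ∎

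## 4. Proof of Theorem 2

We hide a small ball in high dimension, as in classical lower bounds for global optimisation [NY], while preserving stability.

Fix a smooth $\psi:\mathbb R\to[0,1]$ with $\psi(0)=1$ and $\psi=0$ on $[1/4,\infty)$. For a unit vector $w\in\mathbb R^n$, define $g_w:\mathbb R^n\to\mathbb R^{n+1}$ by
$$g_w(u)=\big(u-\psi(|u-w|^2)\,w,\ \ \psi(|u-w|^2)\big).$$
This map has four properties.

- Its first two derivatives are bounded in operator norm, uniformly in $n$ and $w$.
- It has the linear left inverse $(y,t)\mapsto y+tw$, of norm $\sqrt2$.
- $g_w(u)=(u,0)$ whenever $|u-w|\ge1/2$.
- $g_w(w)=(0,1)$.

Write $\ell^2=\bigoplus_{j\ge1}\mathbb R^{2^j}$. Put $a_j=2^{-jb}$ and $K=\{u:\sum_ja_j^{-2}|u_j|^2\le1\}$. Choose independent, uniformly distributed unit vectors $w_j\in\mathbb R^{2^j}$, and set
$$G(u)_j=a_j^p\,g_{w_j}(u_j/a_j).$$
We regard the coordinates of $G(u)$ as coefficients in the orthonormal cosine basis of $L^2[0,1]$. The derivative $G'$ is taken blockwise.

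**Proof of (a).** For $u,v\in K$, the $j$th blocks of $G(v)$ and $G'(v)u$ have norm $O(a_j^p)$. Since $\sum_j2^{j/2}a_j^p<\infty$, (A1) holds.

Let $h=u-v$. Since $|h_j|\le2a_j$, the $j$th block of the Taylor remainder has norm at most $Ca_j^{p-2}|h_j|^2\le C'|h_j|^p$. Then $\sum|h_j|^{2p}\le\|h\|^{2p}$ gives (A2).

We also have $\|G'(v)h\|_\lambda^2\le C\sum a_j^{2p-2}|h_j|^2$. This gives continuity of $G$ and, by truncation, (A3) with $s=bp$.

The left inverses give $\sum a_j^{2p-2}|h_j|^2\le2\|G(u)-G(v)\|_\lambda^2$. By Hölder's inequality,
$$\|h\|^2\le\Big(\sum a_j^{2p-2}|h_j|^2\Big)^{1/p}\Big(\sum a_j^{-2}|h_j|^2\Big)^{1-1/p}\le C\|G(u)-G(v)\|_\lambda^{2/p}.$$
This is (S$_p$).

Each cosine coefficient of $G(\theta)$ has an unbiased empirical estimator with variance $O(1/N)$. Apply the left inverses in the blocks $j\le J$ and set the other blocks to zero. The mean square error is $O(2^Ja_J^{2-2p}/N+a_J^2)$. Choosing $2^J\asymp N^{1/(2bp+1)}$ proves (a).

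**Proof of (b).** Choose $j$ with $16\log T_N\le2^j<32\log T_N$. Let $\theta$ equal $a_jw_j$ in block $j$ and zero elsewhere. Then $G(\theta)$ equals $a_j^p(0,1)$ in block $j$ and zero elsewhere. So the data are independent of all the $w_i$.

Run the algorithm on these data, but answer its calls with $g_{w_j}$ replaced by $u\mapsto(u,0)$. The queries and the output of this modified run are independent of $w_j$.

For fixed $u\in\mathbb R^{2^j}$, the inequality $|u-w_j|\le1/2$ forces $u\neq0$ and $\langle w_j,u/|u|\rangle\ge\sqrt3/2$. A cap $\{w:\langle w,e\rangle\ge t\}$ of the unit sphere in $\mathbb R^n$ has measure at most $e^{-nt^2/2}$. So this event has probability at most $e^{-3\cdot2^j/8}\le T_N^{-6}$.

Therefore, except with probability $(T_N+1)T_N^{-6}\le2N^{-5}$, neither a query nor the output has its $j$th block within $a_j/2$ of $a_jw_j$. In that case the true run coincides with the modified one, and its error exceeds $a_j/2\ge\frac12(32\log T_N)^{-b}$.

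The exceptional probabilities are summable in $N$. By Fubini's theorem, their conditional versions given $G$ are summable for almost every $G$, and hence tend to zero. ∎

## 5. Proof of Theorem 3

We use the scheme of ellipticity, injectivity and compactness from [SU1]. The main point is that orthogonal weights change the kernel of the normal operator only by a Lipschitz function. This lets the argument work for all $\alpha>2$.

### Cited facts

Let $If(z)=\int_0^{\tau(z)} f(\gamma_z(t))\,dt$. Besides Santaló's formula, we use the following.

**(F1)** [PSU, Chapters 3 and 4] On a simple surface, $\exp_x$ is a diffeomorphism from its star-shaped domain onto the surface, and $\exp_x^{-1}y$ is smooth in $(x,y)$. The function $\tau$ is smooth on $\partial_+SM$. The map $I:L^2(M)\to L^2(\lambda)$ is bounded.

**(F2)** [SU1; PSU, Chapter 8] The normal operator $\mathcal N=I^*I$ of $M_1$, formed with the weight $\mu$, is an elliptic pseudodifferential operator of order $-1$ in the interior of $M_1$. Its principal symbol is positive. In particular, Gårding's inequality gives, for $h\in L^2$ supported in $M$,
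$$c\|h\|_{H^{-1/2}}^2-C\|h\|_{H^{-1}}^2\le\langle\mathcal Nh,h\rangle\le C\|h\|_{H^{-1/2}}^2.$$

**(F3)** [MNP, Theorem 2.2 and Corollary 2.3] Uniformly on bounded subsets of $C^1(M;\mathfrak{so}(m))$,
$$\|\Phi-\Psi\|_{L^2}\lesssim\|C_\Phi-C_\Psi\|_{H^1(\partial_+SM)}\lesssim\|\Phi-\Psi\|_{H^1}.$$

### Pseudo-linearisation

Along a geodesic put $P_\Phi(t,t')=U(t)U(t')^{-1}\in SO(m)$, and define
$$I_{\Phi,\Psi}h(z)=\int_0^\tau P_\Phi(0,t)\,h(\gamma_z(t))\,P_\Psi(t,\tau)\,dt.$$
Differentiating $P_\Phi(0,t)P_\Psi(t,\tau)$ in $t$ gives the known identity
$$C_\Phi-C_\Psi=I_{\Phi,\Psi}(\Phi-\Psi).\tag{4}$$
Orthogonality gives $|I_{\Phi,\Psi}h|\le I|h|$, so $I_{\Phi,\Psi}$ is bounded on $L^2$.

Let $\Phi\in C^1$, and let $h$ be smooth and skew-symmetric. By (4), $t^{-1}(C_{\Phi+th}-C_\Phi)=I_{\Phi+th,\Phi}h$. As $t\to0$, this converges to $I_{\Phi,\Phi}h$ in $C^1(\partial_+SM)$, by the smoothness of $\tau$ and the differentiable dependence of ODEs on parameters. Hence (F3) gives
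$$\|h\|_{L^2}\lesssim\|I_{\Phi,\Phi}h\|_{H^1}\lesssim\|h\|_{H^1}.\tag{5}$$
By density, (5) holds on all of $H^1(M;\mathfrak{so}(m))$.

### The normal operator

Let $\Phi,\Psi\in C^1(\mathbb T^2;\mathfrak{so}(m))$. Write $I^1_{\Phi,\Psi}$ for the transform on $M_1$, with the same normalising constant in the measure. Let $d$ be the geodesic distance. Along the geodesic from $x$ to $y$, define a linear map on matrices by
$$Q(x,y)A=P_\Phi(0,d(x,y))\,A\,P_\Psi(0,d(x,y))^T.$$
Expanding the square and using orthogonality,
$$|I^1_{\Phi,\Psi}h(z)|^2=2\iint_{t<t'}\big\langle h(\gamma_z(t)),\,Q(\gamma_z(t),\gamma_z(t'))\,h(\gamma_z(t'))\big\rangle\,dt\,dt'.$$
Santaló's formula and geodesic polar coordinates turn this into
$$\|I^1_{\Phi,\Psi}h\|_\mu^2=\iint\langle h(x),Q(x,y)h(y)\rangle\,\frac{\omega(x,y)}{d(x,y)}\,dx\,dy,$$
where $\omega$ is smooth, positive and independent of $\Phi,\Psi$. If $h$ is supported in $M$, the same computation on $M$ gives the same integral. In that case $\|I^1_{\Phi,\Psi}h\|_\mu=\|I_{\Phi,\Psi}h\|_\mu$.

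Choose $\chi\in C_c^\infty(\operatorname{int}M_1)$ equal to $1$ on an open set $\Omega\supset M$. Let $\mathcal R_{\Phi,\Psi}$ be the symmetric part of the operator on $\mathbb R^2$ with kernel
$$k(x,y)=\chi(x)\chi(y)\,\omega(x,y)\,\frac{Q(x,y)-\mathrm{Id}}{d(x,y)}.$$
By polarisation, all matrix-valued $h,\varphi\in L^2$ supported in $\Omega$ satisfy
$$\langle I^1_{\Phi,\Psi}h,I^1_{\Phi,\Psi}\varphi\rangle_\mu=\langle(\mathcal N+\mathcal R_{\Phi,\Psi})h,\varphi\rangle.\tag{6}$$

**Lemma C.** *(i) The operator $\mathcal R_{\Phi,\Psi}:H^{-1/2}\to H^{1/2}$ is compact. It depends norm-continuously on $(\Phi,\Psi)\in C^1\times C^1$.*

*(ii) If $\Phi,\Psi\in C^1\cap H^2$, it is bounded from $L^2$ to $H^2$ and from $H^{-1/2}$ to $H^{3/2}$.*

*Proof.* Put $\zeta_t(x,y)=\exp_x(t\exp_x^{-1}y)$ and $\Xi(x)A=\Phi(x)A-A\Psi(x)$. Treating $\rho\in[0,\operatorname{diam}M_1]$ as an independent parameter, solve
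$$\partial_tQ_t=\rho\,Q_t\,\Xi(\zeta_t(x,y)),\qquad Q_0=\mathrm{Id},$$
and set
$$F(x,y,\rho)=\int_0^1Q_t\,\Xi(\zeta_t(x,y))\,dt.$$
When $\rho=d(x,y)$ we have $Q_1=Q(x,y)$. Therefore
$$\frac{Q(x,y)-\mathrm{Id}}{d(x,y)}=F(x,y,d(x,y)).$$

(i) The map $\Xi\mapsto F$ is continuous from $C^1$ to $C^1$, and $d$ is Lipschitz. So $k$ belongs to $H^1(\mathbb R^4)$ and depends continuously on $(\Phi,\Psi)$ in that norm. With $\langle\xi\rangle=(1+|\xi|^2)^{1/2}$, the squared Hilbert–Schmidt norm from $H^{-1/2}$ to $H^{1/2}$ is bounded by a multiple of
$$\iint\langle\xi\rangle\langle\eta\rangle\,|\hat k(\xi,\eta)|^2\,d\xi\,d\eta\lesssim\|k\|_{H^1}^2.$$
This proves (i).

(ii) First let $\Phi,\Psi$ be smooth. The constants below depend on them only through their $C^1$ norms. Differentiating the ODE twice and applying Gronwall's inequality gives
$$|F|+|\nabla F|\le C,\qquad|\nabla^2F|\le C(1+S),\qquad S(x,y)=\int_0^1|\nabla^2\Xi|(\zeta_t(x,y))\,dt.$$
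Since $d^2$ is smooth and $d\asymp|x-y|$, we have $|\nabla^2d|\lesssim|x-y|^{-1}$ off the diagonal. Thus
$$|\nabla^2k|\le C\big(|x-y|^{-1}+S(x,y)\big)\quad\text{on }M_1\times M_1.$$
These are also the weak second derivatives, because $\nabla k$ is bounded and the diagonal has codimension two.

The kernel $|x-y|^{-1}$ is bounded on $L^2(M_1)$ by Schur's test. For $t\ge1/2$, the map $y\mapsto\zeta_t(x,y)$ is injective with Jacobian uniformly bounded below. For $t\le1/2$ the same holds in the variable $x$, since $\zeta_t(x,y)=\zeta_{1-t}(y,x)$. Minkowski's inequality and a change of variables give $\|S\|_{L^2(M_1\times M_1)}\lesssim\|\Xi\|_{H^2}$, so $S$ is a Hilbert–Schmidt kernel.

The transposed kernel obeys the same bounds. Hence
$$\|\mathcal R_{\Phi,\Psi}\|_{L^2\to H^2}\le C(1+\|\Xi\|_{H^2}).$$
Mollification and (i) extend this bound to $C^1\cap H^2$. By symmetry the operator is also bounded from $H^{-2}$ to $L^2$. Interpolation completes the proof. ∎

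### The upper bound

Regard fields in $K^\alpha$ as elements of the ball of radius $R$ in $H^\alpha(\mathbb T^2)$. Since $\alpha>2$, this ball is compact in $C^1$. By (6), (F2) and Lemma C(i),
$$\|I_{\Phi,\Psi}h\|_\mu\le C\|h\|_*\qquad(\Phi,\Psi\in K^\alpha,\ h\in L^2(M)).\tag{7}$$
With (4), this is the upper bound.

### The lower bound

Suppose that it fails. Then there are $\Phi_l\ne\Psi_l$ in $K^\alpha$ such that
$$h_l=\frac{1_M(\Phi_l-\Psi_l)}{\|\Phi_l-\Psi_l\|_*}\qquad\text{satisfies}\qquad\|I_{\Phi_l,\Psi_l}h_l\|_\mu\to0.$$
Pass to a subsequence along which $\Phi_l\to\Phi$ and $\Psi_l\to\Psi$ in $C^1(\mathbb T^2)$, with $\Phi,\Psi\in H^\alpha$. We may also assume that $h_l\to h$ weakly in $H^{-1/2}$ and strongly in $H^{-1}$. The limit $h$ is skew-symmetric and supported in $M$.

By (4), $\|C_{\Phi_l}-C_{\Psi_l}\|_\mu\to0$, so $C_\Phi=C_\Psi$. By (F3), $\Phi=\Psi$ on $M$.

Write $\mathcal R=\mathcal R_{\Phi,\Psi}$. The continuity in Lemma C(i) gives
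$$\|I^1_{\Phi,\Psi}h_l\|_\mu^2=\langle(\mathcal N+\mathcal R)h_l,h_l\rangle\to0.\tag{8}$$
If $h=0$, then $\|h_l\|_{H^{-1}}\to0$, and $\langle\mathcal Rh_l,h_l\rangle\to0$ by compactness. Since $\|h_l\|_{H^{-1/2}}=1$, (8) would then contradict Gårding's inequality. So $h\ne0$.

By (6), (8) and Cauchy–Schwarz, $\langle(\mathcal N+\mathcal R)h_l,\varphi\rangle\to0$ for every $\varphi\in C_c^\infty(\Omega)$. Therefore
$$\mathcal Nh=-\mathcal Rh\quad\text{in }\Omega.$$
Lemma C(ii) gives $\mathcal Rh\in H^{3/2}$, so $h\in H^{1/2}$ by elliptic regularity. Applying both facts again gives $\mathcal Rh\in H^2$ and $h\in H^1$.

Now (6) applies to $h$ itself. Since $\Phi=\Psi$ on $M$, it gives $\|I_{\Phi,\Phi}h\|_\mu^2=\langle(\mathcal N+\mathcal R)h,h\rangle=0$. By (5), $h=0$, a contradiction. ∎

## 6. Proof of Theorem 4

### The upper bound

Multiply each $Y_i$ by $\sqrt{\mu(X_i)}\le1$. We obtain model (1) with
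$$\mathcal B=L^2(M;\mathfrak{so}(m)),\qquad G(\Phi)=\sqrt\mu\,C_\Phi,\qquad G'(\Phi)=\sqrt\mu\,I_{\Phi,\Phi}.$$
Take the real orthonormal Fourier basis of $L^2(\mathbb T^2;\mathfrak{so}(m))$, ordered by the size of the frequency $l\in\mathbb Z^2$. Let the $e_j$ be these functions multiplied by $R\langle l\rangle^{-\alpha}$ and restricted to $M$. Then $K=K^\alpha$. Continuity of $G$ and (A1) follow from (4), orthogonality and the Sobolev embedding.

**(A2) with $p=3/2$.** Let $h=\Phi-\Psi$. Identity (4) on a subsegment gives $|P_\Phi(0,t)-P_\Psi(0,t)|\le I|h|$. Hence
$$|C_\Phi-C_\Psi-I_{\Psi,\Psi}h|\le(I|h|)^2.$$
In two dimensions $\|h\|_\infty\lesssim\|h\|_{L^2}^{1/2}\|h\|_{C^1}^{1/2}$. So on any bounded subset of $C^1$,
$$\|C_\Phi-C_\Psi-I_{\Psi,\Psi}h\|_\lambda\lesssim\|h\|_\infty\|h\|_{L^2}\lesssim\|h\|_{L^2}^{3/2}.\tag{9}$$

**(A3) with $s=(2\alpha+1)/4$.** We use an Aubin–Nitsche duality argument. Let $\Pi$ be the projection onto the first $D$ Fourier modes, and let $\Lambda\asymp D^{1/2}$ be the value of $\langle l\rangle$ for the last of them. Given $u$ with $\|u\|_{H^\alpha(\mathbb T^2)}\le R$, let $u_D$ minimise
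$$\|u-w\|_{L^2(M)}^2+\Lambda^{-2\alpha}\|w\|_{H^\alpha(\mathbb T^2)}^2$$
over $w\in\operatorname{ran}\Pi$. Taking $w=\Pi u$ shows that the minimum is at most
$$\Lambda^{-2\alpha}\big(\|u-\Pi u\|_{H^\alpha}^2+\|\Pi u\|_{H^\alpha}^2\big)\le\Lambda^{-2\alpha}R^2.$$
Hence $u_D\in K_D$ and $\|u-u_D\|_{L^2(M)}\le R\Lambda^{-\alpha}$. For $\varphi\in H^{1/2}(\mathbb T^2)$, the Euler–Lagrange equation gives
$$\int_M\langle u-u_D,\varphi\rangle=\int_M\langle u-u_D,\varphi-\Pi\varphi\rangle+\Lambda^{-2\alpha}\langle u_D,\Pi\varphi\rangle_{H^\alpha}\le2R\Lambda^{-\alpha-1/2}\|\varphi\|_{H^{1/2}}.$$
Thus $\|u-u_D\|_*\lesssim D^{-(2\alpha+1)/4}$, and (7) gives (A3).

**(S$_q$) with $q=1+1/(2\alpha)$.** There is a single extension operator that is bounded from the restriction space $H^t(M)$ to $H^t(\mathbb R^2)$ for every real $t$ [R]. Also $\|h\|_{H^{-1/2}(M)}\le\|h\|_*$. Hölder's inequality for the Fourier transform of the extension gives
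$$\|h\|_{L^2(M)}\lesssim\|h\|_*^{2\alpha/(2\alpha+1)}\|h\|_{H^\alpha(M)}^{1/(2\alpha+1)}.$$
Theorem 3 now gives (S$_q$), uniformly on $K^\alpha$.

Since $q<5/4<p$, Theorem 1 applies, and
$$\frac{s}{(2s+1)q}=\frac{\alpha}{2\alpha+3},\qquad\frac2{2s+1}=\frac4{2\alpha+3}.$$
The bound in expectation follows because $K^\alpha$ is bounded.

### The lower bound

Fix a closed square in the interior of $M$. Geodesics meeting it are uniformly transversal to $\partial M$, so $\mu\ge c$ on them.

Fix $\psi\in C_c^\infty((0,1)^2;\mathfrak{so}(m))$ with $\|\psi\|_{L^2}=1$. Place $n_\epsilon\asymp\epsilon^{-2}$ disjointly supported functions $\psi_i(x)=\epsilon^{-1}\psi((x-x_i)/\epsilon)$ in the square. Put
$$\Phi_\xi=c_0\epsilon^{\alpha+1}\sum_i\xi_i\psi_i,\qquad\xi\in\{0,1\}^{n_\epsilon}.$$
For integers $j\ge0$ we have $\|\sum\xi_i\psi_i\|_{H^j}\lesssim\epsilon^{-j-1}$. By interpolation, $\Phi_\xi\in K^\alpha$ when $c_0$ is small. Moreover,
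$$\|\psi_i\|_*^2\lesssim\epsilon\int_{\mathbb R^2}|\eta|^{-1}|\hat\psi(\eta)|^2\,d\eta\lesssim\epsilon.$$

If $\xi$ and $\xi'$ differ in one coordinate, then $C_{\Phi_\xi}-C_{\Phi_{\xi'}}$ is supported where $\mu\ge c$. By Theorem 3, the Kullback–Leibler divergence between the two data laws is
$$\frac N{2\sigma^2}\|C_{\Phi_\xi}-C_{\Phi_{\xi'}}\|_\lambda^2\lesssim c_0^2N\epsilon^{2\alpha+3}.$$
Take $\epsilon=N^{-1/(2\alpha+3)}$ and $c_0$ so small that this is at most $1/2$. Assouad's lemma [T, Theorem 2.12] then says that every estimator of $\xi$ has worst-case expected Hamming error $\gtrsim n_\epsilon$. Since the $\psi_i$ are orthonormal, the minimax mean square error is $\gtrsim n_\epsilon\epsilon^{2\alpha+2}\asymp N^{-2\alpha/(2\alpha+3)}$. ∎

## 7. Warm starts for posterior sampling

Let $\mathcal B$ be a Hilbert space and $e_j=a_j\phi_j$, where $(\phi_j)$ is orthonormal and $0<a_j\lesssim j^{-b}$. Put
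$$E_D=\operatorname{span}(\phi_1,\dots,\phi_D),\qquad\delta_N=N^{-b/(2b+1)},\qquad D_N=N^{1/(2b+1)}.$$
Assume (A1), (A2) and $\|G'(v)h\|_\lambda\le L\|h\|$. Then (A3) holds with $s=b$, after enlarging $L$.

**Corollary 5.** *With probability at least $1-C\exp(-N^c)$, the estimator of Theorem 1 satisfies the following bounds.*

*(a) If* (S$_{1/\gamma}$) *holds at $\theta$ with $\gamma>1/p$, then $\|\hat\theta-\theta\|\lesssim\delta_N^\gamma$.*

*(b) Suppose that $G(u)\ne G(\theta)$ for all $u\in K\setminus\{\theta\}$. Suppose also that $\|G'(\theta)h\|_\lambda\gtrsim D^{-\kappa}\|h\|$ for all $D$ and $h\in E_D$, where $0\le\kappa<b(1-1/p)$. Then $\|\hat\theta-\theta\|\lesssim D_N^\kappa\delta_N$.*

*Proof.* Part (a) is Theorem 1. For (b) we use the linearisation argument of [SU2]. Let $h=u-\theta$ with $u\in K$. Its component orthogonal to $E_D$ has norm $O(D^{-b})$, so
$$\|h\|\lesssim D^\kappa\big(\|G'(\theta)h\|_\lambda+D^{-b}\big).$$
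Put $q=b/(b-\kappa)$, so that $q<p$. Optimising in $D$ gives
$$\|h\|^q\lesssim\|G'(\theta)h\|_\lambda\le\|G(u)-G(\theta)\|_\lambda+L\|h\|^p.$$
For small $\|h\|$ the last term is absorbed. For all other $u$, compactness bounds $\|G(u)-G(\theta)\|_\lambda$ away from zero. So (S$_q$) holds with some constant, and Theorem 1 applies. ∎

The sampling guarantees of [BN] assume an initialiser in $E_D$ within distance $\eta/8$ of the projection of $\theta$. With $b=\alpha/d$ and $\kappa=\kappa_0/2$ in their notation, their Condition 2.5 requires
$$\eta\ge(\log N)^2\max(\delta_N^\gamma,\,D^\kappa\delta_N).$$
For large $N$, the projection of $\hat\theta$ onto $E_D$ is therefore such an initialiser. This holds for every $D$ in case (a), and for $D\asymp D_N$ in case (b).

For the non-Abelian X-ray transform on the disc, [BN] prove the gradient bound in (b) with $\kappa=1/4$ for a class of fields. On any ellipsoid bounded in $C^1$, (F3) gives identifiability and (9) gives $p=3/2$. For those fields, case (b) therefore supplies the warm start in polynomial time whenever $b>3/4$.
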